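\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\de}{\delta}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\z}{\zeta}
\newcommand{\ph}{\varphi}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\ba}{\mathbf a}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Universality of the topological expansion]
{Universality of the topological expansion for non-integrable models on random 3-valent graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}


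\begin{abstract}
We count 3-valent graphs of genus $g$ weighted by an arbitrary weak interaction of finite range, which may depend on the graph and on spins at its vertices. We prove that the asymptotics known for the cubic random matrix model, with the exponent $(5g-7)/2$ and the Painlev\'e I constants, persist in every genus, up to two normalizations that do not depend on $g$. We prove the same universality for the critical Ising model on these graphs: every weak perturbation of finite range has a critical point with the exponent $(7g-10)/3$, the constants of the $(3,4)$ string equation, and the scaling function of Boulatov and Kazakov. The proofs rest on an exact reduction to a two-matrix model with a multi-trace potential.
\end{abstract}

\keywords{Random matrices, topological expansion, universality, Ising model, two-dimensional quantum gravity, string equations, topological recursion.}

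\maketitle

\section{Introduction and statement of the main results}

This paper continues the study of the cubic random matrix model, which was begun by Br\'ezin, Itzykson, Parisi and Zuber \cite{BIPZ} and made rigorous by Bleher and Dea\~no \cite{BD}. Our aim is to show that the asymptotic laws of its topological expansion, and those of the Ising model coupled to it, do not depend on exact solvability.

Take $2j$ vertices, each with three cyclically ordered labelled half-edges. Let $\mathcal G_{j,g}$ be the set of pairings of the half-edges that give a connected ribbon graph of genus $g$. The term of genus $g$ in the free energy of the matrix model with potential $M^2/2-uM^3$ is
\begin{equation}\label{Fu}
F^{(2g)}(u)=\sum_{j\ge1}\frac{f^{(2g)}_{2j}u^{2j}}{(2j)!},
\end{equation}
where $f^{(2g)}_{2j}=|\mathcal G_{j,g}|$. By \cite[Theorems 1.2--1.4]{BD},
\begin{equation}\label{BD}
f^{(2g)}_{2j}=\frac{K_{2g}\,(2j)!\,j^{\frac{5g-7}2}}{u_c^{2j}}\left(1+\cO(j^{-1/2})\right),
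\qquad u_c=\frac{3^{1/4}}{18}.
\end{equation}
The constants $K_0=1/\sqrt{6\pi}$, $K_2=1/48,\dots$ are positive and are generated by a formal solution of the Painlev\'e I equation. The interpretation of \eqref{BD} as two-dimensional quantum gravity assumes that it is \emph{universal}: a small change in the local weights of the graphs should alter neither the exponent nor the constants. A general change of this kind, however, destroys the orthogonal polynomials and the Toda equation on which the proof of \eqref{BD} is based.

To formulate the problem, fix an integer $\rho\ge0$. The \emph{ball} $B(v)$ around a vertex $v$ consists of the vertices at distance at most $\rho$ from $v$ and of the edges having an endpoint at distance less than $\rho$. Its other half-edges are left unpaired and are called \emph{legs}. Let the vertices carry independent spins $\theta_v$, all with the same law on an arbitrary measurable space. An \emph{interaction of range $\rho$} is a bounded measurable complex function $\ph$ of a centered ball and its spins, invariant under isomorphisms. We write $\ph_v$ for its value on $B(v)$ and $\|\ph\|$ for its supremum norm, and we set
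\begin{equation}\label{model2}
f^{(2g)}_{2j}(\ph)=\sum_{\Gamma\in\mathcal G_{j,g}}\mathbb E\exp\sum_{v\in\Gamma}\ph_v .
\end{equation}
For small $\|\ph\|$ this covers spin systems at high temperature, as well as weights on the occurrences of any finite list of patterns, which may overlap.

\begin{theorem}\label{Th1}
For every $\rho$ there exist $\varepsilon_0>0$ and nonvanishing holomorphic functions $u_c(\ph)$, $A(\ph)$ on the ball $\|\ph\|<\varepsilon_0$, with $u_c(0)=3^{1/4}/18$ and $A(0)=1$, such that for every $g\ge0$, as $j\to\infty$,
\begin{equation}\label{main2}
f^{(2g)}_{2j}(\ph)=\frac{K_{2g}\,A(\ph)^{g-1}\,(2j)!\,j^{\frac{5g-7}2}}{u_c(\ph)^{2j}}\left(1+\cO(j^{-1/2})\right).
\end{equation}
Here $K_{2g}$ are the constants in \eqref{BD}.
\end{theorem}

Our main result concerns matter which is itself critical. Add Ising spins $\sigma_v=\pm1$, allow $\ph$ to depend on them too, and set
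\begin{equation}\label{model3}
f^{(2g)}_{2j}(\nu,h,\ph)=\sum_{\Gamma\in\mathcal G_{j,g}}\sum_{\sigma}\nu^{\,e(\sigma)}\,
\mathbb E\exp\sum_{v\in\Gamma}(h\sigma_v+\ph_v),
\end{equation}
where $e(\sigma)$ is the number of edges whose ends have equal spins. For $\ph=0$ this is the model solved by Kazakov \cite{Kaz} and by Boulatov and Kazakov \cite{BK}. It is critical at $h=0$ and
\[
\nu=\nu_0=1+2\sqrt7 .
\]
The perturbation $\ph$ may contain next-nearest-neighbor couplings, multi-spin terms, and couplings between the spins and the geometry. It need not be even in the spins.

\begin{theorem}\label{Th2}
There are absolute constants $K^*_{2g}>0$ with the following property. For every $\rho$ there exist $\varepsilon_0>0$ and holomorphic functions $\nu_c,h_c,u_c,A$ on the ball $\|\ph\|<\varepsilon_0$ such that for every $g\ge0$, as $j\to\infty$,
\begin{equation}\label{main3}
f^{(2g)}_{2j}\big(\nu_c(\ph),h_c(\ph),\ph\big)=
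\frac{K^*_{2g}\,A(\ph)^{g-1}\,(2j)!\,j^{\frac{7g-10}3}}{u_c(\ph)^{2j}}\left(1+\cO(j^{-1/3})\right).
\end{equation}
These functions are real for real $\ph$, the last two do not vanish, and
\[
\nu_c(0)=\nu_0,\qquad h_c(0)=0,\qquad u_c(0)^2=\frac{10}{9(\nu_0^2-1)^3},\qquad A(0)=1 .
\]
\end{theorem}

The exponent in \eqref{main3} corresponds to the string susceptibility $-1/3$, the value predicted in \cite{KPZ} for central charge $1/2$. The constants $K^*_{2g}$ are generated by the $(3,4)$ string equation of \cite{BDKS}, see Appendix \ref{App}. In both theorems $\varepsilon_0$ does not depend on $g$.

The next theorem describes the phase transition at $(\nu_c,h_c)$. For real parameters define the free energy per vertex,
\[
\mathfrak f(\nu,h)=\limsup_{j\to\infty}\frac1{2j}\ln\frac{f^{(0)}_{2j}(\nu,h,\ph)}{(2j)!},
\]
and the scaling function
\begin{equation}\label{scal}
\mathcal F(\tau,H)=\inf_{s>\max(\tau,0)}\left(s^3-\frac32\,\tau s^2+\frac{3H^2}{2(s-\tau)^2}\right).
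\end{equation}

\begin{theorem}\label{Th3}
Let $\ph$ be real and sufficiently small. There exist real analytic functions $\mathfrak f_{\rm reg}(\nu,h)$ and $h_*(\nu)$, with $h_*(\nu_c)=h_c$, and real constants $\gamma_0>0$ and $\gamma_1,\gamma_2\ne0$, such that as $(\nu,h)\to(\nu_c,h_c)$,
\begin{equation}\label{main4}
\mathfrak f(\nu,h)=\mathfrak f_{\rm reg}(\nu,h)+\gamma_0\,\mathcal F(\tau,H)+o\big(|\tau|^3+|H|^{6/5}\big),
\end{equation}
where $\tau=\gamma_1(\nu-\nu_c)$ and $H=\gamma_2(h-h_*(\nu))$. If $\ph$ is invariant under $\sigma\mapsto-\sigma$, then $h_c=0$ and one can take $h_*\equiv0$.
\end{theorem}

Observe that $\mathcal F(\tau,0)=-\frac12\max(\tau,0)^3$ and $\mathcal F(0,H)=\frac52|H|^{6/5}$. Thus the third order transition and the magnetic exponent found in \cite{BK} are universal.

Universality of \eqref{BD} with respect to the allowed valences is known for many families of maps, see \cite{BC,Gao,Cha} and the recent paper \cite{BGH}. Those families are exactly solvable. The closest precedent for Theorem \ref{Th1} is the work of Malyshev \cite{Mal}, who treated planar triangulations with compact spins at high temperature by a cluster expansion. For the unperturbed Ising model, rigorous results include \cite{BMS,CT} and the analysis of the critical quartic two-matrix integral by Duits, Hayford and Lee \cite{DHL}. We know of no earlier proof of universality for critical matter on random graphs under general local perturbations. On the square lattice, the corresponding theorems of Pinson and Spencer (see \cite{Spe}) and of Giuliani, Greenblatt and Mastropietro \cite{GGM} use a multiscale renormalization. As in those works, our interaction has to be weak. Our results concern the coefficients of the topological expansion, and all matrix integrals below are formal.

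On random graphs no multiscale analysis turns out to be needed. The argument has three steps.
\begin{itemize}
\item A Mayer expansion turns $\ph$ into a perturbation of the two-matrix model by traces of arbitrary words in both matrices. Integration by parts then removes the second matrix from the perturbation exactly. This operation is familiar from the loop equations for mixed traces \cite{Sta}. The point here is that it keeps the perturbation small, even when the spins are critical.
\item What remains is a multi-trace perturbation, or a model of stuffed maps in the sense of Borot \cite{Bor}. We express it through the ordinary two-matrix model with a self-consistent potential, and we show that the cusp of the spectral curve survives.
\item We estimate the topological recursion near the cusp, following the idea of the singular limits in \cite{EO}, and show that the multi-trace terms are of lower order in each genus. Power counting of this kind appears in the physical literature on touching surfaces \cite{DDSW,KH}.
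\end{itemize}

Section \ref{red} contains the reduction. Sections \ref{curve} and \ref{free} deal with the spectral curve and the free energy, and Section \ref{crit} with the critical point. The theorems are proved in Sections \ref{proof12} and \ref{proof3}.

\section{Reduction to a multi-trace two-matrix model}\label{red}

We treat both models together, and label \eqref{model2} by $p=2$ and \eqref{model3} by $p=3$. Put
\begin{equation}\label{pot}
\begin{aligned}
p=2:&\quad V_1(x)=x^2-\frac{x^3}3,&& V_2(y)=\frac{y^2}2,&& w=9u^2,\\
p=3:&\quad V_1(x)=\frac{\nu x^2}2-\frac{e^{h}x^3}3,&& V_2(y)=\frac{\nu y^2}2-\frac{e^{-h}y^3}3,&& w=9(\nu^2-1)^3u^2 .
\end{aligned}
\end{equation}
Let $\lambda=w$ for $p=2$ and $\lambda=(w,\nu,h)$ for $p=3$, with $(\nu,h)$ always close to $(\nu_0,0)$. Let $\Phi_g(w)$ be the series \eqref{Fu} of the perturbed model, written in the variable $w$.

Set $\hbar=w/N$. For a function $\Psi$ of two $N\times N$ Hermitian matrices, let
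\begin{equation}\label{int}
\langle\Psi\rangle=\frac1{Z_0}\int\Psi\,e^{-\hbar^{-1}\Tr\left(V_1(M_1)+V_2(M_2)-M_1M_2\right)}dM_1dM_2 .
\end{equation}
Here $Z_0$ normalizes the Gaussian part, and the cubic terms are expanded and integrated by the Wick theorem. For $p=2$ the propagator of $M_1$ is $\hbar$. For $p=3$ the propagator is $\hbar\nu/(\nu^2-1)$ between equal matrices and $\hbar/(\nu^2-1)$ between different ones. A connected ribbon graph of genus $g$ with $\ell$ faces carries the factor $\hbar^{2g-2}w^\ell$, which is $N^{2-2g}w^j$ for a 3-valent graph with $2j$ vertices. Hence $\ln\langle1\rangle=\sum_g N^{2-2g}\Phi_g$ when $\ph=0$.

\begin{proposition}\label{reduction}
There are power series $T_g(m)=T_g(m;\lambda,\ph)$ in $m=(m_1,m_2,\dots)$, independent of $N$, such that
\begin{equation}\label{redu}
\sum_{g\ge0} N^{2-2g}\Phi_g(w)=\ln\Big\langle\exp\sum_{g\ge0}\hbar^{2g-2}\,T_g\big(\hbar\Tr M_1,\hbar\Tr M_1^2,\dots\big)\Big\rangle .
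\end{equation}
For any $C,R\ge1$ there is $\varepsilon_0>0$, independent of $g$, such that each $T_g$ converges absolutely and uniformly for $|m_k|\le CR^k$, $|w|\le C$, $\|\ph\|<\varepsilon_0$, and is holomorphic in all its arguments. The sum of the absolute values of its terms tends to zero as $\ph\to0$.
\end{proposition}

\begin{proof}
Expand $\exp\sum_v\ph_v=\sum_S\prod_{v\in S}(e^{\ph_v}-1)$ over sets $S$ of marked vertices. Call the connected components of $\bigcup_{v\in S}B(v)$ \emph{polymers}. Thus a polymer is a connected 3-valent ribbon graph with legs, marked vertices and (for $p=3$) Ising spins. It is the union of the balls around its marked vertices, and no leg is at distance less than $\rho$ from a marked vertex.

Gluing legs does not change the balls around marked vertices. Therefore the configurations $(\Gamma,\sigma,S)$ are exactly the gluings of a collection of polymers and of single unmarked vertices, with no constraint. Distinct polymers have no common vertex, so the expectation over the $\theta_v$ factorizes.

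Give each polymer the Feynman weights of its vertices and edges, the factor $\mathbb E\prod_{v\in S}(e^{\ph_v}-1)$, and its symmetry factor. Label a leg by $M_2$ if its vertex has spin $-1$, and by $M_1$ otherwise. Each face contributes the trace of the word read on its legs, which is $N$ if there are none. If $\mathcal P(M_1,M_2)$ is the sum of these terms over all polymers, then the left side of \eqref{redu} equals $\ln\langle e^{\mathcal P}\rangle$.

Multiplying $e^{\Tr M_1M_2/\hbar}$ by $(M_2)_{ba}$ is the same as applying $\hbar\,\partial/\partial(M_1)_{ab}$ to it. Integration by parts in $M_1$ therefore gives $\langle e^{\mathcal P}\rangle=\langle\Psi(M_1)\rangle$, where
\[
\Psi\,e^{-\Tr V_1(M_1)/\hbar}=
\exp\Big(-\hbar\sum_{a,b}\frac{\partial^2}{\partial(M_1)_{ab}\,\partial(M_2)_{ba}}\Big)
e^{\mathcal P-\Tr V_1(M_1)/\hbar}\,\Big|_{M_2=0}.
\]
The right side is again a sum over ribbon graphs. They are built from polymers and from the 2-valent and 3-valent vertices of $-\Tr V_1/\hbar$, by gluing every $M_2$-leg to an $M_1$-leg with the weight $-\hbar$. The components without polymers are isolated vertices, and they reproduce $e^{-\Tr V_1/\hbar}$. So $\ln\Psi$ is the sum over the connected graphs containing a polymer, which we call \emph{clusters}.

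All legs of a cluster are labelled $M_1$. Suppose it has genus $g$, $\ell$ faces without legs, and further faces with $k_1,k_2,\dots$ legs. By the Euler formula it contributes a multiple of
\[
\hbar^{2g-2}w^\ell\prod_i\hbar\Tr M_1^{k_i}.
\]
This defines $T_g$.

Every vertex of a cluster outside its polymers is adjacent to a polymer. This has two consequences. First, the coefficient of $\hbar^{2g-2}w^\ell$ in \eqref{redu} is a finite sum, since $g$ and $\ell$ determine the number of 3-valent vertices. This justifies the formal manipulations. Second, a cluster with $n$ polymer vertices has at most $4n$ vertices. There are $\cO_g(13^E)$ rooted maps of genus $g$ with $E$ edges \cite{BC}. So the number of such clusters, with all their markings, is $\cO_g(C_1^n)$ with $C_1$ absolute.

At least $n/L$ of the polymer vertices are marked, where $L=3\cdot2^\rho$ bounds the size of a ball. For $\|\ph\|\le1/2$ the term of a cluster is thus at most $C_2^n(2\|\ph\|)^{n/L}$, where $C_2$ depends only on $C$ and $R$. The remaining claims follow.
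\end{proof}

\section{The spectral curve and the topological recursion}\label{curve}

Let $\cB$ be the Banach space of series $t(x)=\sum_{k\ge1}t_kx^k$ with the norm $\sum|t_k|R^k$, where $R\ge1$ is fixed below. Define $F_g(\lambda,t)$ by
\[
\ln\big\langle e^{\Tr t(M_1)/\hbar}\big\rangle=\sum_{g\ge0}\hbar^{2g-2}F_g(\lambda,t).
\]
These are the free energies of the ordinary two-matrix model with potentials $V=V_1-t$ and $V_2$. A graph of genus $g$ with $\ell$ faces and $n$ vertices coming from $t$ has at most $3(n+\ell+2g)$ edges. Hence $F_g$ converges in a neighborhood of $w=0$, $t=0$ which does not depend on $g$. We write $D$ for the derivative in $t$.

\subsection{Construction}
Let $\cC$ be a positively oriented circle centered at $z=0$. For a function holomorphic near $\cC$, denote by $[\,\cdot\,]_k$ its Laurent coefficients, and by $[\,\cdot\,]_{\ge0}$, $[\,\cdot\,]_{>0}$, $[\,\cdot\,]_{<0}$ the corresponding parts of its Laurent series. The \emph{spectral curve} is
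\begin{equation}\label{xy}
x(z)=z+a_0+\frac{a_1}z+\frac{a_2}{z^2},\qquad y(z)=\frac rz+[V'(x)]_{\ge0},
\end{equation}
where $\ba=(a_0,a_1,a_2,r)$ solves the planar string equations
\begin{equation}\label{string}
[V'(x)]_{-1}=r+w,\qquad [V_2'(y)]_{-k}=a_k,\quad k=0,1,2 .
\end{equation}
The function $y$ is holomorphic inside $\cC$ except at $z=0$, and $a_2=0$ for $p=2$. For $w=0$, $t=0$ we take the solution $\ba=0$. The Jacobian of \eqref{string} with respect to $\ba$ at this point is $\pm(V_1''(0)V_2''(0)-1)^2\ne0$.

We call the curve \emph{regular} if $x'$ has $p$ simple zeros in $\C\setminus\{0\}$ and $y'$ vanishes at none of them. Put $w_0=\sqrt3/36$ for $p=2$ and $w_0=10$ for $p=3$.

\begin{proposition}\label{unpert}
Let $t=0$ and, for $p=3$, $(\nu,h)=(\nu_0,0)$. The solution $\ba(w)$ is continuous in the disk $|w|\le w_0$ and holomorphic at every point of it except $w_0$. The curve is regular for $w\ne0,w_0$.
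\end{proposition}

\begin{proof}
For $p=2$, equations \eqref{string} are solved in terms of a parameter $b$ by
\begin{equation}\label{sol2}
a_0=\frac{1-b}2,\quad a_1=r=\frac{1-b^2}8,\quad w=\frac{b(1-b^2)}8,\quad y=x+bz-z^2 .
\end{equation}
The point $\ba=0$ is $b=1$. Put $b_c=3^{-1/2}$. On the line $\Re b=b_c$ we have $|w|\ge w_0$, with equality only at $b_c$. Both the condition $dw/db=0$ and the existence of a common zero of $x'$ and $y'$ force $3b^2=1$.

For $p=3$ they are solved by
\begin{equation}\label{sol3}
\begin{gathered}
x=z+\frac{\nu_0-b}2+\frac{rb}z-\frac{r^2}{z^2},\qquad y(z)=x(r/z),\qquad r=\frac{27+2b-b^2}{8b},\\
w=r(b^2-1+2r)=\frac{(27+2b-b^2)(4b^3-b^2-2b+27)}{32b^2}.
\end{gathered}
\end{equation}
The point $\ba=0$ is $b=\nu_0$. Put $b_c=3$. For $b=3\pm i\sqrt k$, $k\ge0$, the squared moduli of the two factors in the last numerator are
\[
64(9+k)+k^2\qquad\text{and}\qquad1600(9+k)+425k^2+16k^3 .
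\]
So again $|w|\ge w_0$ on the line $\Re b=b_c$, with equality only at $b_c$. Moreover,
\begin{equation}\label{dw}
\frac{dw}{db}=-\frac{3(b-3)^2(b+3)(2b^2+3b+9)}{16b^3}.
\end{equation}
Let $r\ne0$. The zeros $z_i$ of $x'$ are the roots of $z^3-rbz+2r^2$, whose discriminant is
\begin{equation}\label{disc}
4r^3(b^3-27r)=\frac{r^3}{2b}\,(b-3)(8b^3+24b^2+99b+243).
\end{equation}
The last factor has all its roots in the left half-plane, since $24\cdot99>8\cdot243$. The zeros of $y'$ are $r/z_i$. If $z_iz_j=r$ with $i\ne j$, then the third root is $-2r$, which gives $4r=b+1$ and $b^2=9$. If $z_i^2=r$, then $4r=(b-1)^2$, which gives $(b-3)(2b^2+3b+9)=0$.

Thus in both cases the half-plane $\Re b>b_c$ contains no critical point or pole of $w(b)$, and the curve is regular there unless $r=0$. The component of $\{|w(b)|<w_0\}$ containing the initial point lies in this half-plane, so it is mapped conformally onto the disk. Its closure meets the line $\Re b=b_c$ exactly at $b_c$, where $w=w_0$. Finally, $r=0$ implies $w=0$.
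\end{proof}

We now choose $\cC$ to enclose the zeros of $x'$ for all these curves, and then $R$ so that $|x|<R-1$ on $\cC$. In what follows $\ba$ stays in a small neighborhood of this compact family.

\subsection{Variations of the curve}
The following identity is standard in Whitham theory, cf.\ \cite{Kri}. We use $d$ for the differential in $z$, and $\de$ for a variation of the parameters.

\begin{lemma}\label{whit}
For any variation $(\de\ba,\de\lambda,\de t)$ of a solution that satisfies the linearization of \eqref{string},
\begin{equation}\label{Omega}
\Om:=\de y\,dx-\de x\,dy=d[(\de V)(x)]_{>0}-d[(\de V_2)(y)]_{<0}-\de w\,\frac{dz}z .
\end{equation}
The Jacobian of \eqref{string} with respect to $\ba$ is nonzero at every regular curve.
\end{lemma}

\begin{proof}
On $\cC$ we have $y=V'(x)-w/z+\cO(z^{-2})$, in the sense of Laurent series. Hence $\Om=d(\de V)(x)-\de w\,dz/z+\cO(z^{-2})dz$. At $z=0$ we have $x=V_2'(y)+\cO(z)$, and hence $\Om=-d(\de V_2)(y)+\cO(z^{-1})dz$. These two relations determine all Laurent coefficients of $\Om$.

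If $\de\lambda=0$ and $\de t=0$, then $\Om=0$. On a regular curve $\de x$ then vanishes at the $p$ zeros of $x'$. It is a polynomial in $1/z$ of degree less than $p$, so $\de x=0$, and then $\de y=0$.
\end{proof}

Note that $\Om$ is unchanged if $z$ is replaced by another coordinate depending on the parameters.

\subsection{Derivatives of the free energies}
On a regular curve put $\om_{0,2}=dz_1dz_2/(z_1-z_2)^2$. For $2g-2+n>0$ and $J=\{z_2,\dots,z_n\}$, define
\begin{equation}\label{TR}
\begin{aligned}
\om_{g,n}(z_1,J)=\sum_{x'(\alpha)=0}\mathop{\rm Res}_{z=\alpha}\;
&\frac{\int_{\bar z}^z\om_{0,2}(z_1,\cdot)}{2(y(\bar z)-y(z))\,dx(z)}
\Big[\om_{g-1,n+1}(z,\bar z,J)\\
&+\sum_{\substack{g_1+g_2=g\\ J_1\sqcup J_2=J}}\om_{g_1,|J_1|+1}(z,J_1)\,\om_{g_2,|J_2|+1}(\bar z,J_2)\Big].
\end{aligned}
\end{equation}
Here $z\mapsto\bar z$ is the local involution at $\alpha$ preserving $x$, and the terms containing $\om_{0,1}$ are omitted. We use the solution of the formal two-matrix model by Chekhov, Eynard and Orantin \cite{CEO}, see also \cite[Chapters 3 and 8]{Eyn} and \cite{BCCG}.

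\begin{theorem}[see \cite{CEO}]\label{CEO}
For small $w\ne0$ and sufficiently small $t$,
\begin{align}
DF_0[f]&=-\frac1{2\pi i}\oint_\cC f(x)\,y\,dx,\label{DF0}\\
D^nF_g[f_1,\dots,f_n]&=\frac1{(2\pi i)^n}\oint_{\cC^n}\prod_{i=1}^n f_i(x(z_i))\;\om_{g,n},\qquad 2g-2+n>0.\label{DFg}
\end{align}
\end{theorem}

The theorem is usually stated for polynomial potentials. The terms $t_1x+t_2x^2$ are absorbed by a shift of the matrices and a change of the Gaussian part, and the case $t\in\cB$ follows by density. Integration by parts gives
\begin{equation}\label{varm}
\de\oint_\cC f(x)\,y\,dx=\oint_\cC f(x)\,\Om ,
\end{equation}
so that, by \eqref{Omega},
\begin{equation}\label{D2F0}
D^2F_0[f_1,f_2]=\frac1{2\pi i}\oint_\cC f_1(x)\,d[f_2(x)]_{>0}.
\end{equation}
These formulae make sense for all $f_i$ holomorphic in $|x|<R$, and we use them for analytic continuation. Expression \eqref{DFg} is holomorphic at regular curves. Expressions \eqref{DF0} and \eqref{D2F0} are holomorphic at all curves.

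Derivatives in $w$ reduce to derivatives in $t$. At fixed $N$, the operator $w\partial_w$ inserts $\hbar^{-1}\Tr(V+V_2-M_1M_2)-N^2$ into the integral. Translations and dilations of the matrices show that, under the integral,
\begin{gather*}
\Tr M_2=\Tr V'(M_1),\qquad \Tr V_2'(M_2)=\Tr M_1,\\
\Tr M_2V_2'(M_2)=\Tr M_1M_2+\hbar N^2=\Tr M_1V'(M_1).
\end{gather*}
Since $V_2$ is a linear combination of $yV_2'$, $V_2'$ and $y$, we obtain
\begin{equation}\label{ward}
(w\partial_w+2g-2)F_g=DF_g[\psi]+\de_{g0}\,C_0w^2 .
\end{equation}
Here $C_0$ is a constant, and $\psi$ is a linear combination of $V$, $xV'$, $V'$ and $x$ with coefficients holomorphic in $\nu,h$.

\section{The expansion of the perturbed free energy}\label{free}

Let $m_k=m_k(\ba,\lambda,t)$ be the right side of \eqref{DF0} for $f=x^k$. It is affine in $t$, and $m_k=\cO(R^k)$ for $\|t\|\le1$. Consider the self-consistency equation
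\begin{equation}\label{self}
t_k=\frac{\partial T_0}{\partial m_k}(m),\qquad k\ge1 .
\end{equation}
By Proposition \ref{reduction} and the Cauchy estimates, its right side is a contraction of the unit ball of $\cB$ when $\ph$ is small. So it has a unique solution $t(\ba,\lambda,\ph)$, which is holomorphic and vanishes at $\ph=0$. Let $\cM_\ph$ be the set of points $(\ba,\lambda)$ satisfying \eqref{string} with this $t$. We have thus obtained a holomorphic perturbation of a system of four equations. It is a perturbation of a special kind, as the next lemma shows.

\begin{lemma}\label{tangent}
For variations tangent to $\cM_\ph$, the quantities $\de t$, $\de m$ and $\Om$ are linear in $\de\lambda$, with coefficients holomorphic in $(\ba,\lambda,\ph)$. In particular,
\begin{equation}\label{Omlam}
\Om=\Om_w\,\de w+\Om_\nu\,\de\nu+\Om_h\,\de h,
\end{equation}
with only the first term for $p=2$. At $\ph=0$ these forms are given by \eqref{Omega} with $\de t=0$.
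\end{lemma}

\begin{proof}
By \eqref{Omega} and \eqref{varm}, $\de m-D^2F_0\,\de t$ is linear in $\de\lambda$ with holomorphic coefficients. By \eqref{self}, so is $\de t-D^2T_0\,\de m$, where $D^2T_0$ is the Hessian in $m$. The operator $1-D^2T_0\,D^2F_0$ is invertible, since $D^2F_0$ is bounded and $D^2T_0$ is small.
\end{proof}

By a \emph{diagram} we mean a connected bipartite multigraph with vertices of types $F$ and $T$, each vertex $i$ carrying a genus $g_i\ge0$. The genus of the diagram is $\sum g_i$ plus its number of independent cycles. To evaluate a diagram, place the tensor $D^{k_i}F_{g_i}$ or $D^{k_i}T_{g_i}$ at each vertex of valence $k_i$, contract along the edges, and divide by the number of automorphisms. The contractions converge, because the $F$-tensors are bounded multilinear forms on $\cB$ and the $T$-tensors are absolutely summable with the weights $R^k$.

\begin{proposition}\label{diagrams}
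For small $w$ and $\ph$, at the point of $\cM_\ph$ close to $\ba=0$,
\begin{equation}\label{Phi0}
w^2\Phi_0=F_0(\lambda,t)+T_0(m)-\sum_k t_km_k ,
\end{equation}
and the right side is stationary in $t$ and $m$. For $g\ge1$, the function $w^{2-2g}\Phi_g$ is the sum of all diagrams of genus $g$ with no univalent vertex of genus $0$, evaluated at $(t,m)$.
\end{proposition}

\begin{proof}
The insertion of $\hbar\Tr M_1^k$ is produced by $\hbar^2\partial/\partial t_k$. Hence \eqref{redu} reads
\[
\sum_g\hbar^{2g-2}w^{2-2g}\Phi_g=\ln\Big[e^{\sum\hbar^{2g-2}T_g(\hbar^2\partial_t)}\,e^{\sum\hbar^{2g-2}F_g(\lambda,t)}\Big]_{t=0}.
\]
By the Leibniz rule, the coefficient of $\hbar^{2g-2}$ is the sum of all diagrams of genus $g$, evaluated at $t=m=0$.

The sums over planted trees of genus $0$ of the two types satisfy $m=DF_0(t)$ and \eqref{self}. A diagram of positive genus is obtained in a unique way by attaching such trees to a diagram with no univalent vertex of genus $0$. By the Taylor formula, attaching them moves the point of evaluation to $(t,m)$. For $g=0$, the three terms of \eqref{Phi0} count trees with a marked $F$-vertex, $T$-vertex and edge, and a tree has one more vertex than edges.

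These are identities of formal series in $w$ and in an auxiliary factor $\epsilon$ multiplying all the $T_g$. For fixed $g$ there are finitely many diagrams up to insertion of bivalent vertices of genus $0$. The insertions sum to geometric series in $\epsilon D^2T_0\,D^2F_0$, or to the trace of a logarithm for $g=1$. So for small $\ph$ the right sides are holomorphic for small $w$ and $|\epsilon|<2$. The coefficient of each power of $w$ is a polynomial in $\epsilon$, and we may set $\epsilon=1$.
\end{proof}

\begin{corollary}\label{holo}
The derivatives $\Phi_0'$ and $\Phi_0''$ in $w$ extend to holomorphic functions on $\cM_\ph\cap\{w\ne0\}$. For $g\ge1$, the function $\Phi_g'$ continues analytically along any holomorphic branch $\ba(w)$ of regular curves in $\cM_\ph$.
\end{corollary}

\begin{proof}
By stationarity, $\Phi_0'$ may be computed from \eqref{Phi0} with $t$ and $m$ frozen. By \eqref{ward} it equals $w^{-3}DF_0[\psi]$ plus a holomorphic function of $(\lambda,t,m)$. By Lemma \ref{tangent} and \eqref{varm}, its variation is linear in $\de\lambda$ with holomorphic coefficients. This proves the first claim. The second follows from \eqref{DFg}, using \eqref{ward} for the diagram consisting of the single vertex $F_g$.
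\end{proof}

\section{The critical point}\label{crit}

Introduce the model curves
\begin{equation}\label{modelcurve}
\begin{aligned}
p=2:&\qquad X_*(\xi)=\xi^2,&& Y_*(\xi)=\xi^3+\xi,\\
p=3:&\qquad X_*(\xi)=\xi^3-3\xi,&& Y_*(\xi)=\xi^4-4\xi^2 .
\end{aligned}
\end{equation}

\begin{proposition}\label{arc}
For small $\ph$ there is an arc $s\mapsto(\ba,\lambda)\in\cM_\ph$, holomorphic in $(s,\ph)$ near $(0,0)$, which for $\ph=0$ is the arc \eqref{sol2} or \eqref{sol3} near $b=b_c$. For $p=3$, the parameters $\nu$ and $h$ have constant values $\nu_c(\ph)$, $h_c(\ph)$ on it. Along the arc,
\begin{equation}\label{ws}
w=w_c(\ph)-c_0s^p+\cO(s^{p+1}),\qquad c_0\ne0 .
\end{equation}
There is a local coordinate $\z$ on the curve, holomorphic in $(s,\ph)$, such that for $s=\mu^2$ and $\z=\mu\xi$,
\begin{equation}\label{local}
x=x_0+\mu^pX_*(\xi),\qquad y=y_0+y_p(x-x_0)+y_*\mu^{p+1}\big(Y_*(\xi)+\cO(\mu)\big).
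\end{equation}
Here $x_0,y_0,y_p$ do not depend on $\xi$, and $y_*=y_*(\ph)\ne0$. The remaining zero $z_f$ of $x'$ is simple, stays away from $\z=0$, and satisfies $y'(z_f)\neq0$. All these objects are real for real $\ph$.
\end{proposition}

The statement about $z_f$ will follow by continuity, because it holds for the critical curves at $\ph=0$. There $z_f=-\sqrt r$ for $p=2$ and $z_f=-2$ for $p=3$.

\subsection{Proof for $p=2$}
Near $z=\sqrt r$ write $x=x_0+\z^2$ and $y=\sum y_k\z^k$. Take first $\ph=0$ and $b=b_c$. Equations \eqref{string} can be solved successively for $a_2,a_1,r,w$ in terms of $a_0$, so they have full rank. By \eqref{sol2}, $x''y'''-x'''y''=2x'''\ne0$, so $y_3\ne0$. The coefficient $y_1$ is a nonzero multiple of $b-2\sqrt r$, which has a simple zero at $b_c$.

Hence for small $\ph$ the set $\cM_\ph$ is locally a smooth curve with the coordinate $s=y_1/y_3$, and \eqref{local} holds. At $s=0$ both $dx$ and $dy$ vanish at $\z=0$, and therefore so does $\Om$. But $\Om_w$ is close to $-dz/z$. By \eqref{Omlam}, $dw/ds=0$ at $s=0$. The second derivative is nonzero by continuity from $\ph=0$. \qed

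\subsection{Proof for $p=3$}
At the base point $\ph=0$, $b=3$ we have, with $a=\sqrt7-1$,
\[
x=a+3+\frac{(z-1)^3}{z^2},\qquad x+y=2a+6-\frac{(z-1)^4}{z^2}.
\]
For nearby parameters there is a coordinate $\z$ near $z=1$, holomorphic in the parameters and real for real ones, in which $x$ is a cubic polynomial \cite{Lev}. We write
\begin{gather*}
x=x_0+X,\qquad y=y_0+y_3X+Y,\\
X=\z^3-3s\z,\qquad Y=y_1\z+y_2\z^2+y_4\z^4+\cO(\z^5).
\end{gather*}
At the base point $s=y_1=y_2=0$ and $y_4\ne0$. Computing variations at fixed $\z$, we find
\begin{equation}\label{Theta}
\begin{gathered}
\Om=\Theta+(\de y_0-y_3\de x_0)\,dX-\de x_0\,dY+\de y_3\,X\,dX,\\
\Theta=\de Y\,dX-\de X\,dY .
\end{gathered}
\end{equation}

\emph{Step 1. At the base point, the forms $\Om_w,\Om_\nu,\Om_h,dX,dY,X\,dX$ are linearly independent modulo $\cO(\z^6)d\z$.}
With $z=e^\vartheta$, formula \eqref{Omega} gives
\begin{gather*}
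\Om_w=-d\vartheta,\qquad \Om_\nu=2(\cosh2\vartheta+a\cosh\vartheta)\,d\vartheta,\\
\Om_h=-2\big(\sinh3\vartheta+2a\sinh2\vartheta+(a^2+3)\sinh\vartheta\big)\,d\vartheta .
\end{gather*}
Also $dx-dy=4(\cosh2\vartheta-\cosh\vartheta)\,d\vartheta$. Since $a>0$, the span of $\Om_w$, $\Om_\nu$ and $dx-dy$ contains $(\cosh\vartheta-1)^kd\vartheta$ for $k=0,1,2$. These forms vanish to the orders $0,2,4$. The forms $\Om_h$, $dx+dy$ and $X\,dX$ vanish to the orders $1,3,5$. This proves the claim.

\emph{Step 2. For small $\ph$, the set $\cM_\ph$ is locally a manifold with coordinates $s,y_1,y_2$.}
By the inverse function theorem, it suffices to show that a variation at the base point is zero if it satisfies the linearization of \eqref{string} and $\de s=\de y_1=\de y_2=0$. For such a variation $\Theta=\cO(\z^6)d\z$. Then \eqref{Omlam}, \eqref{Theta} and Step 1 give $\de\lambda=0$, $\de x_0=0$ and $\Om=0$.

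As $\de x_0=\de s=0$, the variation of $x$ at fixed $z$ has a double zero at $z=1$. As $\Om=0$, it also vanishes at $z_f=-2$. Being quadratic in $1/z$, it vanishes identically, and then $\de y=0$.

We define the \emph{critical point} by $s=y_1=y_2=0$. Let $(w_c,\nu_c,h_c)$ and $y_*$ be the values of $\lambda$ and $y_4$ there. They are holomorphic in $\ph$.

\emph{Step 3. Normal form of the map $\cM_\ph\to\{\lambda\}$.}
Give $\z,s,y_2,y_1$ the weights $1,2,2,3$, and give variations the same weights. Write $\cO_k$ for a function or 1-form on $\cM_\ph$ whose Taylor series has only terms of weight at least $k$. Up to terms of total weight at least $7$,
\[
\frac{\Theta}{3\,d\z}=(y_1\de s-s\,\de y_1)\z+(2y_2\de s-s\,\de y_2)\z^2+\de y_1\,\z^3+(\de y_2+4y_*\de s)\z^4 .
\]
We now work modulo $dX$, $dY$, $X\,dX$ and $\cO(\z^6)d\z$. The quotient has the basis $d\z$, $\z\,d\z$, $\z^4d\z$. The relations are $\z^2\equiv s$, $\z^5\equiv4s\z^3-3s^2\z$ and, up to terms of weight at least $4$, $4y_*\z^3\equiv-y_1-2y_2\z$. None of them lowers weights. Thus \eqref{Omlam} and \eqref{Theta} give
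\begin{equation}\label{reduced}
\Om_w\de w+\Om_\nu\de\nu+\Om_h\de h\equiv3(\eta_0+\eta_1\z+\eta_4\z^4)\,d\z,
\end{equation}
where
\begin{align*}
\eta_0&=s(2y_2\de s-s\,\de y_2)-\frac{y_1\de y_1}{4y_*}+\cO_7,\\
\eta_1&=y_1\de s-\Big(s+\frac{y_2}{2y_*}\Big)\de y_1+\cO_6,\\
\eta_4&=\de y_2+4y_*\de s+\cO_3 .
\end{align*}
By Step 1 and continuity, \eqref{reduced} is an invertible linear system for $\de\lambda$. Its entry at the column $\Om_w$ and the row $d\z$ is nonzero. So is its minor at the columns $\Om_w,\Om_h$ and the rows $d\z,\z\,d\z$.

By Cramer's rule, $\nu-\nu_c$ is a nonzero multiple of $y_2+4y_*s$ plus $\cO_3$. We can therefore use the coordinates $s$, $q=y_1/(4y_*)$ and $\tau=\gamma_1(\nu-\nu_c)$, where $\gamma_1\ne0$ is chosen so that
\begin{equation}\label{y2}
y_2=y_*(2\tau-4s)+\cO_3 .
\end{equation}
For variations with $\de\tau=0$ we get $\eta_0=-\frac43y_*\de P+\cO_7$ and $\eta_1=4y_*\de Q+\cO_6$, where
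\[
P=s^3-\frac32\,\tau s^2+\frac32\,q^2,\qquad Q=(s-\tau)q .
\]
The first two rows of \eqref{reduced} then show that $\de w$ and $\de h$ are $\cO_5$. So the coefficients of these rows may be frozen at the critical point, with an error $\cO_7$. We keep the first row, eliminate $\de w$ from the second, and integrate from the line $s=q=0$. If $w_*(\nu)$ and $h_*(\nu)$ denote the values of $w$ and $h$ on this line, the result is
\begin{equation}\label{normal}
\begin{aligned}
W&:=c_0^{-1}\big(w_*(\nu)-w-c_1(h-h_*(\nu))\big)=P+\cO_7,\\
H&:=\gamma_2\big(h-h_*(\nu)\big)=Q+\cO_6,
\end{aligned}
\end{equation}
where $c_0\ne0$, $c_1$ and $\gamma_2\ne0$ are holomorphic in $\ph$.

\emph{Step 4. The arc.}
Put $\tau=0$ and $q=ks^2$. The equation $H=0$, divided by $s^3$, becomes $k+{\rm const}+\cO(s)=0$. It has a unique holomorphic solution $k(s,\ph)$. This defines the arc. Formula \eqref{ws} follows from \eqref{normal}, and \eqref{local} from \eqref{y2}.

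For $\ph=0$, the arc \eqref{sol3} lies in $\{\tau=H=0\}$. The function $s$ is a coordinate on it, because \eqref{disc} has a simple zero at $b=3$. By \eqref{dw}, $W=\cO(s^3)$ on it, which forces $q=\cO(s^2)$. So it is the arc just constructed. \qed

\smallskip
We also note that $c_0>0$ for real $\ph$. Indeed, for $\ph=0$ and $b$ slightly larger than $3$, the zeros of $x'$ are real, so that $s>0$, while $w<w_0$.

\section{Proof of Theorem \ref{Th1} and Theorem \ref{Th2}}\label{proof12}

\subsection{The recursion near the cusp}
Let $\om^*_{g,n}$ be the forms \eqref{TR} of the model curve \eqref{modelcurve}. Put
\[
\kappa_{g,n}=\frac1{(2\pi i)^n}\oint\xi_1\cdots\xi_n\,\om^*_{g,n},
\]
the integral being taken over large circles. These numbers depend only on $p,g,n$. From \eqref{TR},
\[
\kappa_{0,3}=\sum_{X_*'(\alpha)=0}\frac1{X_*''(\alpha)Y_*'(\alpha)},
\]
which is $1/2$ for $p=2$ and $-1/12$ for $p=3$. Let $c(f)$ be the derivative of $[f(x)]_{>0}$ with respect to $\z$, at $\z=0$ and $s=0$.

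\begin{lemma}\label{scaling}
Let $n\ge1$ and $2g-2+n>0$. Along the arc of Proposition \ref{arc}, $D^nF_g$ is meromorphic at $s=0$, and
\begin{equation}\label{order}
D^nF_g[f_1,\dots,f_n]=y_*^{2-2g-n}\,s^{(2p+1)(1-g)-pn}\Big(\kappa_{g,n}\prod_{i=1}^nc(f_i)+\cO(s)\Big),
\end{equation}
uniformly for $f_i$ bounded in $|x|\le R-\frac12$.
\end{lemma}

\begin{proof}
By \eqref{local} the curve is regular for small $s\ne0$. Put $\Lambda=y_*\mu^{2p+1}$. The forms $\hat\om_{g,n}=\Lambda^{2g-2+n}\om_{g,n}$ satisfy \eqref{TR} with the kernel multiplied by $\Lambda$.

The zeros of $dx$ are the \emph{near} points $\xi=\alpha$, where $X_*'(\alpha)=0$, and the \emph{far} point $z_f$. For $k\ge1$, let $e_{\alpha,k}$ be the rational form whose only pole is at $\xi=\alpha$, with the same polar part as $d(\xi-\alpha)^{-k}$. Let $e_{f,k}=\mu\,d(z-z_f)^{-k}$. These forms are holomorphic in $\mu$. Away from $\z=0$ they are all $\cO(\mu)$, while for bounded $\xi$,
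\[
e_{\alpha,k}=d(\xi-\alpha)^{-k}+\cO(\mu^2)d\xi,\qquad e_{f,k}=\cO(\mu^2)d\xi .
\]
The Taylor expansions of $\om_{0,2}(z_1,z)$ in $z$, at a near point and at the far point, are
\begin{equation}\label{Bexp}
-\sum_{k\ge1}\frac{e_{\alpha,k}(z_1)}k\,d(\xi-\alpha)^k\qquad\text{and}\qquad
-\frac1\mu\sum_{k\ge1}\frac{e_{f,k}(z_1)}k\,d(z-z_f)^k .
\end{equation}

We claim that $\hat\om_{g,n}$ is a finite linear combination of products of these forms, with coefficients holomorphic at $\mu=0$. We claim moreover that at $\mu=0$ a coefficient vanishes if its product contains a far form, and otherwise equals the corresponding coefficient of $\om^*_{g,n}$. The proof is by induction on $2g-2+n$.

In the residue at $z_f$, a factor $\mu^{-1}$ can come only from \eqref{Bexp}. This happens once in the kernel and at most twice in the bracket. So this residue contributes coefficients of order $\Lambda\mu^{-3}=\cO(\mu^2)$.

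At a near point, the involution in the variable $\xi$ is that of the model curve, and
\[
\Lambda^{-1}\big(y(\bar z)-y(z)\big)dx=\big(Y_*(\bar\xi)-Y_*(\xi)\big)\big(1+\cO(\mu)\big)dX_* .
\]
Also $\om_{0,2}(z,\bar z)\to d\xi\,d\bar\xi/(\xi-\bar\xi)^2$. So this residue is holomorphic in $\mu$, and at $\mu=0$ it reduces to the recursion for the model curve. This proves the claim.

Since $e_{\alpha,k}=\cO(z^{-2})dz$ at infinity,
\[
\frac1{2\pi i}\oint_\cC f(x)\,e_{\alpha,k}=\mathop{\rm Res}_{\xi=\alpha}\,[f(x)]_{>0}\,e_{\alpha,k}
=-\mu\big(\de_{k1}c(f)+\cO(\mu)\big).
\]
The same integral of $e_{f,k}$ is $\cO(\mu)$. Substitution into \eqref{DFg} gives \eqref{order} with the error $\cO(\mu)$. The left side is a single-valued function of $s=\mu^2$, so the error is $\cO(s)$.
\end{proof}

\subsection{The leading singularities}
Let $\chi=\psi/w+dt/dw$, where the derivative is taken along the arc. By Lemma \ref{tangent}, $\chi$ is holomorphic at $s=0$. Below, $c(\chi)$ refers to its value there.

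Consider a diagram of genus $g\ge1$ from Proposition \ref{diagrams}, other than the single vertex $F_g$. The numbers $2g_i-2+k_i$ are nonnegative, and their sum over all vertices is $2g-2$. The $T$-vertices and the summed chains of bivalent vertices of genus $0$ are holomorphic at $s=0$. By \eqref{order}, each remaining $F$-vertex has order in $s$ at least
\[
-\Big(p+\frac12\Big)(2g_i-2+k_i)+\frac{k_i}2,\qquad k_i\ge1 .
\]
Orders are integers. Hence the sum of these diagrams is $\cO(s^{(2p+1)(1-g)+1})$ for $g\ge2$, and it is holomorphic for $g=1$. By \eqref{ws}, $d/dw=\cO(s^{1-p})\,d/ds$. Using \eqref{ward} for the single vertex, we obtain
\begin{equation}\label{lead1}
w^{2-2g}\Phi_g'=DF_g[\chi]+\cO\big(s^{(2p+1)(1-g)-p+1}\big),\qquad g\ge1 .
\end{equation}

For $g=0$, recall that if $S(w,Z)$ is stationary in $Z$ at $Z(w)$, then the third derivative of $S(w,Z(w))$ equals the third derivative of $S$ in the fixed direction $(1,Z'(w))$. We apply this to \eqref{Phi0} with $Z=(t,m)$, and use \eqref{ward} to trade $\partial_w$ for $D$. The direction is bounded by Lemma \ref{tangent}. The functions $F_0$, $DF_0$, $D^2F_0$, $\Phi_0'$, $\Phi_0''$ and the derivatives of $T_0$ are bounded too. Therefore
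\begin{equation}\label{lead0}
w^2\Phi_0'''=D^3F_0[\chi,\chi,\chi]+\cO(1).
\end{equation}

It remains to find $c(\chi)$. By \eqref{ward}, along the arc,
\[
\frac d{dw}D^3F_0[x,x,x]=D^4F_0[\chi,x,x,x]+\cO(s^{1-p}).
\]
We evaluate both sides by \eqref{order} and \eqref{ws}, and compare the coefficients of $s^{1-2p}$. Since $c(x)=dz/d\z\ne0$, this gives
\[
\frac{(p-1)\kappa_{0,3}}{p\,c_0}=\frac{\kappa_{0,4}\,c(\chi)}{y_*}.
\]
Hence $\kappa_{0,4}\ne0$ and $c(\chi)=\kappa\,y_*/c_0$, where $\kappa=(p-1)\kappa_{0,3}/(p\kappa_{0,4})$ is a nonzero number depending only on $p$.

Put $\Delta=1-w/w_c$. We invert \eqref{ws} as $s=s_1\Delta^{1/p}(1+\cO(\Delta^{1/p}))$, where the root $s_1=s_1(\ph)$ is chosen to match, at $\ph=0$, the branch of Proposition \ref{unpert}. Let
\[
\mathcal A(\ph)=\frac{w_c^2}{y_*^2\,s_1^{2p+1}} .
\]
Take $n=3$ for $g=0$ and $n=1$ for $g\ge1$. Then \eqref{order}, \eqref{lead1} and \eqref{lead0} combine into
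\begin{equation}\label{sing}
w_c^n\,\frac{d^n\Phi_g}{dw^n}=\mathcal A(\ph)^{g-1}\,\Delta^{(2+\frac1p)(1-g)-n}\Big(\kappa^n\kappa_{g,n}+\cO(\Delta^{1/p})\Big).
\end{equation}

\subsection{Extraction of the coefficients}
Remove from the disk $|w|\le w_0$ a small open disk around $w_0$. On the remaining compact set the Jacobian of the unperturbed system is nonzero, by Proposition \ref{unpert} and Lemma \ref{whit}. So for small $\ph$ the branch of $\cM_\ph$ issuing from $w=0$ continues to a fixed neighborhood of this set. It consists of regular curves outside a small disk around $w=0$, and in that disk the series $\Phi_g$ converge.

Near $w_0$ the branch is continued by the arc of Proposition \ref{arc}. Indeed, on the overlap the two agree for $\ph=0$, and hence for small $\ph$ by local uniqueness. By Corollary \ref{holo}, all the $\Phi_g$ are therefore holomorphic in a disk of radius larger than $|w_c|$, cut along the ray $w_c\cdot[1,\infty)$. None of the smallness conditions imposed on $\ph$ depends on $g$.

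The transfer theorem \cite[Chapter VI]{FS} now applies to \eqref{sing}. The coefficient of $w^j$ in $\Phi_g$ is
\begin{equation}\label{coef}
\mathcal A(\ph)^{g-1}\,w_c^{-j}\,j^{(2+\frac1p)(g-1)-1}
\left(\frac{\kappa^n\kappa_{g,n}}{\Gamma\big(n+(2+\frac1p)(g-1)\big)}+\cO(j^{-1/p})\right).
\end{equation}
Put $A(\ph)=\mathcal A(\ph)/\mathcal A(0)$, and return to the variable $u$ by \eqref{pot}. For $p=2$, comparison with \eqref{BD} at $\ph=0$ identifies the constants as $K_{2g}$. This proves Theorem \ref{Th1}.

For $p=3$ we obtain \eqref{main3} with absolute constants $K^*_{2g}$. They are nonnegative, as limits of positive quantities. They are nonzero because $\kappa_{0,3}\ne0$ and, by Appendix \ref{App}, $\kappa_{g,1}\ne0$ for $g\ge1$. This proves Theorem \ref{Th2}.

\begin{remark}
For $p=2$, recursion \eqref{TR} gives $\kappa_{0,4}=-3/4$ and $\kappa_{1,1}=-1/16$. So $\kappa=-1/3$, and \eqref{coef} yields $K_2=1/48$, in agreement with \cite{BD}.
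\end{remark}

\section{Proof of Theorem \ref{Th3}}\label{proof3}

Let $p=3$ and let all parameters be real. The series $\Phi_0$ has positive coefficients. By the Pringsheim theorem its radius of convergence $w_{\rm rad}$ is its first singularity on the positive axis. Let $W_{\rm rad}$ be the corresponding value of the variable $W$ in \eqref{normal}, and put $\varrho=|\tau|^{1/2}+|H|^{1/5}$. Up to an analytic term, $\mathfrak f=-\frac12\ln w_{\rm rad}$. So \eqref{main4} will follow, with $\gamma_0=c_0/(2w_c)$, once we show that
\begin{equation}\label{Wrad}
W_{\rm rad}=\mathcal F(\tau,H)+o(\varrho^6).
\end{equation}
All estimates below are uniform for small $\ph$.

Let $G(s)$ be the function under the infimum in \eqref{scal}. Then
\[
G'(s)=3\,\frac{s(s-\tau)^4-H^2}{(s-\tau)^3}.
\]
Let $s_0\ge\max(\tau,0)$ be the root of the numerator. It is continuous in $(\tau,H)$ and is $\cO(\varrho^2)$. For $s>s_0$ we have $G'>0$ and $0\le G''\le C(s+\varrho^2)$. As $s\downarrow s_0$, we have $G\to\mathcal F(\tau,H)$ and $G'\to0$. Fix $0<\eta<1$ and put $s_\eta=s_0+\eta\varrho^2$. Then
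\begin{equation}\label{Geta}
0<G'(s_\eta)\le C\eta\varrho^4,\qquad 0\le G(s_\eta)-\mathcal F(\tau,H)\le C\eta\varrho^6,
\end{equation}
where here and below $C$ does not depend on $\eta$.

For $s\ge s_\eta$ the scaled variables $\tau/s$ and $H/s^{5/2}$ lie in a compact set depending on $\eta$, on which $(s-\tau)/s$ and $G'(s)/s^2$ are positive. We apply the implicit function theorem to the second equation in \eqref{normal}, in the scaled variable $q/s^{3/2}$. For $s_\eta\le s\le\bar s$, where $\bar s=\bar s(\eta)$ is small, it gives a real analytic solution $q(s)$ along which
\[
W=G(s)+\cO_\eta(s^{7/2}),\qquad \frac{dW}{ds}=G'(s)+\cO_\eta(s^{5/2})>0 .
\]
As $\varrho\to0$, the point with $s=\bar s$ tends to a point of the critical arc at which $\cM_\ph\to\{\lambda\}$ is locally invertible. So for small $\varrho$ this solution continues the branch issuing from $w=0$. By Corollary \ref{holo}, $\Phi_0''$ is given along it by a holomorphic function $U$ on $\cM_\ph$. Thus $\Phi_0$ has no singularity on the positive axis up to the value $w_\eta$ corresponding to $s_\eta$, and $w_{\rm rad}\ge w_\eta$.

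For the opposite bound, write $U=U_0+c_2s+c_3\tau+\cO_3$. By \eqref{sing} with $g=0$, we have $c_2\ne0$. Hence, by \eqref{Geta}, for small $\varrho$,
\begin{equation}\label{third}
\Phi_0'''(w_\eta)\ge\frac1{C\eta\varrho^4}.
\end{equation}
The weighted homogeneous polynomials $\tau,P,Q$ have no common complex zero except the origin. So $\cM_\ph\to\{\lambda\}$ is a finite branched covering near the critical point, and $U=U_0+\cO(\varrho^2)$ at all its points with $W=\cO(\varrho^6)$. The values of $U$ on a fiber are the roots of a monic polynomial with coefficients holomorphic in $\lambda$. By analytic continuation, $\Phi_0''(w)$ remains one of these roots for $w<w_{\rm rad}$.

If $w_\eta\le w<\min(w_{\rm rad},w_\eta+\varrho^6)$, the convexity of $\Phi_0''$ therefore gives
\[
(w-w_\eta)\,\Phi_0'''(w_\eta)\le\Phi_0''(w)-\Phi_0''(w_\eta)\le C\varrho^2 .
\]
By \eqref{third}, $w_{\rm rad}-w_\eta\le C\eta\varrho^6$ for small $\eta$. Since $\eta$ is arbitrary, this and \eqref{Geta} prove \eqref{Wrad}.

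Finally, suppose that $\ph$ is even in the spins, so that $\mathfrak f$ is even in $h$. If $h_*(\nu)$ is small and nonzero, and $|\tau|^{5/2}/|h_*|$ is small, then \eqref{main4} shows that for $|h|\le2|h_*|$,
\[
\mathfrak f=(\text{affine function of }h)+\frac52\,\gamma_0\,|\gamma_2(h-h_*)|^{6/5}+o(|h_*|^{6/5}).
\]
Such a function is not even. Taking $\tau=0$, we conclude that $h_c=0$ for small $\ph$. It follows in the same way that $h_*=\cO(|\tau|^{5/2})$, and so $h_*=\cO(\tau^3)$ by analyticity. Since $\mathcal F$ is continuous and weighted homogeneous, replacing $h_*$ by $0$ changes it by $o(\varrho^6)$. This proves Theorem \ref{Th3}.

\appendix

\section{The $(3,4)$ string equation and the constants $K^*_{2g}$}\label{App}

Berg\`ere, Borot and Eynard \cite{BBE} proved that the topological recursion on the curve \eqref{modelcurve} with $p=3$ computes the tau function of the $(3,4)$ string equation. In our notation, the numbers $\kappa_{g,1}$, $g\ge1$, agree up to nonzero factors with the coefficients $v_g$ of the formal solution
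\[
U(t)=t^{1/3}-\sum_{g\ge1}v_g\,t^{-e_g},\qquad e_g=\frac{7g-1}3,
\]
of the equation
\[
U^3-UU''-\frac12(U')^2+\frac2{27}\,U''''=t .
\]
We show that all $v_g$ are positive.

Put $E_i=e_i(e_i+1)$. We have $v_1=1/18$ and $v_2=1925/26244$. For $g\ge3$, with $e=e_{g-1}$ and all summation indices positive,
\begin{equation}\label{vrec}
\begin{aligned}
3v_g={}&\Big(e^2+\frac{2e}3-\frac29\Big)v_{g-1}-\frac2{27}\Big(e^2+\frac e3-\frac29\Big)E_{g-2}v_{g-2}\\
&+3\sum_{i+j=g}v_iv_j-\sum_{i+j+k=g}v_iv_jv_k-\sum_{i+j=g-1}\Big(E_j+\frac{e_ie_j}2\Big)v_iv_j .
\end{aligned}
\end{equation}
We prove by induction that
\begin{equation}\label{ratio}
\frac{E_i}6\le\frac{v_{i+1}}{v_i}\le\frac{E_i}3 .
\end{equation}
This holds for $i=1$. Assume it for $i\le g-2$. Since $E_{2i}\ge2E_i$, comparison of successive ratios gives $v_iv_j\le v_1v_{i+j-1}$ for $i+j\le g$. Using also $2e_ie_j\le E_i+E_j$ and $E_jv_j\le6v_{j+1}$, we bound the absolute values of the three terms in the second line of \eqref{vrec} by
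\[
\frac{g-1}6\,v_{g-1},\qquad\frac{g^2}{648}\,v_{g-1},\qquad\frac{g-2}2\,v_{g-1}.
\]
Therefore
\[
\frac{5e^2}9+\frac{14e}{27}-\frac{10}{81}-\frac{g^2}{648}-\frac{g-2}2\le\frac{3v_g}{v_{g-1}}\le e^2+\frac{2e}3+\frac{g-1}6 .
\]
For $e=(7g-8)/3$ and $g\ge3$, the left side is at least $e(e+1)/2$ and the right side is at most $e(e+1)$. This is \eqref{ratio} for $i=g-1$. \qed

\end{document}
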